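# Gaussian tails in the local semicircle law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Wigner matrices with sub-Gaussian entries, discrete laws included, we prove that $N\eta\,|m(z)-m_{sc}(z)|$ is sub-Gaussian, uniformly in $N$ and in $z=E+\mathrm i\eta$ in the whole upper half-plane. The Gaussian exponent is optimal, and the hypothesis on the entries is necessary. We deduce gap probability bounds with quadratic exponent at all scales, and the bound $2e^{-cN^2x^3}$ for the left tail of the largest eigenvalue. We also determine the logarithmic asymptotics of both tails of the bulk counting function, with the exact constant, for all deviations between the central limit scale and the number of eigenvalues in the interval.

## 1. Introduction

Let $H=(x_{ij}/\sqrt N)$ be an $N\times N$ Hermitian matrix. The variables $(x_{ij})_{i\le j}$ are independent and centered, and
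$$\|x_{ij}\|_{\psi_2}:=\inf\{s>0:\mathbb E e^{|x_{ij}|^2/s^2}\le2\}\le K .$$
The off-diagonal $x_{ij}$ are either all real with variance $1$ (the case $\beta=1$), or all have independent real and imaginary parts of variance $1/2$ (the case $\beta=2$). They need not be identically distributed or have densities.

Let $\lambda_j$ be the eigenvalues, $\mathcal N_I$ the number of them in $I$, and $\mu$ the semicircle law on $[-2,2]$. For $z=E+\mathrm i\eta$ with $\eta>0$, put
$$G=(H-z)^{-1},\qquad m=\frac1N\operatorname{Tr}G,\qquad m_{sc}=\int\frac{\mu(dx)}{x-z},$$
$$X(z)=N\eta\,(m-m_{sc}),\qquad \nu=\sum_j\delta_{\lambda_j}-N\mu .$$

### Previous results

Erdős, Schlein and Yau [1, Corollary 4.2] proved the semicircle law in the bulk for $\eta\ge N^{-2/3}\log N$, for smooth entry laws satisfying a logarithmic Sobolev inequality. Their bound on the probability of an error $\varepsilon$ is $\exp(-cN\eta\varepsilon\min\{1/\log N,N\eta^2\varepsilon\})$. Their sup-norm bounds on eigenvectors have since been made sharp [17, 18], and we do not consider eigenvectors here.

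The optimal scale $\eta\gg1/N$ was reached in [2]. The optimal error $1/(N\eta)$ was reached in [3] up to logarithmic-type factors, which were removed in [5]. The known tail bounds are as follows.

* **Stieltjes transform.** Götze, Naumov, Tikhomirov and Timushev [7], improving [5, 6], proved $\mathbb E|X|^p\le(Cp)^p$ for restricted ranges of $p$ and $z$, assuming only $4+\delta$ moments. This corresponds to an exponential tail. Concentration of measure [8] gives a Gaussian tail of the right order only for $\eta\asymp1$. A local law with Gaussian tails at all scales is known for $\beta$-ensembles, including the GOE and GUE, by Bourgade, Mody and Pain [9]. Its proof uses the joint eigenvalue density.
* **Counting function.** Tao and Vu [4] proved $\mathbb P(|\nu(I)|\ge t)\le N^Ce^{-ct^\alpha}$ when the third moments vanish. They report $\alpha=2/5-o(1)$ for sub-Gaussian entries and $\alpha=1$ under four matching moments, and they ask for the best exponent. Bourgade, Lopatto and Zeitouni [10] proved the Gaussian upper bound with the sharp constant in the bulk, for deviations $t=O(\log N)$ and entries with stretched exponential tails. Döring and Eichelsbacher [11] treated moderate deviations $t=o(\log N)$ under moment matching.
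* **Overcrowding and the edge.** Nguyen [12] proved overcrowding bounds with quadratic exponent, for counts exceeding a large multiple of $N|I|$. The bound $\mathbb P(\lambda_{\max}\le2-x)\le Ce^{-cN^2x^3}$ is due to Ledoux and Rider [13] for the Gaussian ensembles. For Wigner matrices it was obtained in [14, 15] in a window of logarithmic width on the Tracy–Widom scale.

### New results

**Theorem 1.** There is $c=c(K)>0$ such that, for all $N$, all $z=E+\mathrm i\eta$ with $\eta>0$, and all $t\ge0$,
$$\mathbb P\Big(|m(z)-m_{sc}(z)|\ge\frac t{N\eta}\Big)\le2e^{-ct^2}.$$
Equivalently, $\mathbb E|X(z)|^p\le(Cp)^{p/2}$ for all $p\ge1$.

**Corollary 2.** The following hold with constants depending only on $K$.

(a) For $0<\eta\le1$ and $\varepsilon>0$,
$$\mathbb P\Big(\sup_{|\operatorname{Re}z|\le2,\ \eta\le\operatorname{Im}z\le1}|m(z)-m_{sc}(z)|\ge\varepsilon\Big)\le C\eta^{-1}e^{-c(\varepsilon N\eta)^2}.$$

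(b) For every interval $I\subset[-2,2]$, $0<\varepsilon<1$ and $t\ge0$,
$$\mathbb P\big(|\nu(I)|\ge\varepsilon N\mu(I)+t\big)\le2e^{-c\varepsilon^4t^2}.$$

(c) For every interval $I\subset[-2,2]$ and $0<x\le4$,
$$\mathbb P(\mathcal N_I=0)\le2e^{-c(N\mu(I))^2},\qquad\mathbb P(\lambda_{\max}\le2-x)\le2e^{-cN^2x^3}.$$

(d) For every interval $I\subset\mathbb R$ and $t>0$,
$$\mathbb P(|\nu(I)|\ge t)\le2\exp\big(-ct^2/\log^2(2+N/t)\big).$$

In the bulk we find the exact rate.

**Theorem 3.** Fix $\kappa>0$. Let $I$ be either an interval in $[-2+\kappa,2-\kappa]$, with $r=2$ and $d=|I|$, or a half-line $(-\infty,E]$, $|E|\le2-\kappa$, with $r=1$ and $d=1$. For $t>0$ put $\ell=\log(2+Nd/t)$.

(i) There is $c=c(K,\kappa)>0$ such that $\mathbb P(|\nu(I)|\ge t)\le2e^{-ct^2/\ell}$ for all $N$, $I$ and $t$.

(ii) Consider any sequence of $(H,I,t)$, with $K,\kappa,\beta,r$ fixed, such that $\ell\to\infty$ and $t^2/\ell\to\infty$. Then, for either sign,
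$$\log\mathbb P\big(\pm(\mathcal N_I-N\mu(I))\ge t\big)=-(1+o(1))\,\frac{\beta\pi^2}{2r}\,\frac{t^2}{\log(Nd/t)} .$$

The range in (ii) is $\sqrt{\log(Nd)}\ll t\ll Nd$, and no moment matching is assumed. For $I=(-\infty,0]$ the rate agrees with the Coulomb gas calculation [16] for Gaussian matrices.

These results answer the question of Tao and Vu for sub-Gaussian entries: every $\alpha<2$ is admissible, and $\alpha=2$ is not. Section 5 also shows that the exponent in Theorem 1 is optimal and that sub-Gaussianity is necessary. To my knowledge, Theorems 1 and 3 and Corollary 2 are new for general Wigner matrices, already for Bernoulli entries.

### Method

We test the self-consistent equation against a weight of the form $e^{\tau|X|}$, and condition on everything but one row. The weight then tilts that row by a Lipschitz function of a few quadratic forms. The Hanson–Wright inequality shows that the tilt moves the mean of these forms by $O(\tau/(N\eta))$, for all $\tau$ up to order $N\eta$. A response linear in $\tau$ gives a Gaussian tail.

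Several ingredients come from earlier work. Testing the self-consistent equation in the manner of Stein's method is from [6, 7], and the multiplicative descent in $\eta$ is from [5]. Exponential weights are used in Stein's method by Chatterjee [21] and in loop equations by Johansson [20].

Constants $c,C$ depend only on $K$ unless stated otherwise. We use freely the equivalence between Gaussian tails and bounded $\psi_2$ norm, and Minkowski's integral inequality for that norm.

## 2. Preliminaries

### Deterministic facts

Write $z[s]=E+\mathrm is\eta$. If $f$ is an analytic self-map of the upper half-plane, the Schwarz–Pick lemma gives $\eta|f'(z)|\le\operatorname{Im}f(z)$. Integrating this gives, for $s\ge1$,
$$|f(z)|\le s|f(z[s])|,\qquad\frac1s\le\frac{\operatorname{Im}f(z)}{\operatorname{Im}f(z[s])}\le s,\qquad|f(z)-f(z[s])|\le(s-1)\operatorname{Im}f(z[s]).\tag{1}$$

We use the following functions of $z$:
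$$\rho=\operatorname{Im}m_{sc},\qquad k=N\eta,\qquad n=k\rho,\qquad\sigma^2=\rho/k,\qquad b=z+2m_{sc}.$$
The equation $m_{sc}^2+zm_{sc}+1=0$ gives
$$|z+m_{sc}|^2=|m_{sc}|^{-2}=1+\eta/\rho,\qquad m_{sc}'=\frac{m_{sc}^2}{1-m_{sc}^2}.\tag{2}$$
In particular $\rho<1$ and $|z+m_{sc}|>1$. Also $n\le N$ and $|b|\ge2\rho$. For $|E|\le4$ we have $\rho\ge\eta/(36+\eta^2)$.

### The initial scale

Set
$$\mathfrak p(z)=\mathbb P\big(|m(z)-m_{sc}(z)|\ge\rho/8\big).$$
Exponential Markov gives $\mathbb P(\operatorname{Tr}H^2>CN)\le e^{-N^2}$. Moreover,
$$|m+1/z|\le\eta^{-2}(N^{-1}\operatorname{Tr}H^2)^{1/2},\qquad |m_{sc}+1/z|\le\eta^{-2}.$$
We can therefore fix $R=R(K)\ge6$ such that
$$\mathfrak p(z)\le e^{-N^2}\le e^{-n^2}\qquad(|E|\le4,\ \eta\ge R).\tag{3}$$

Let $\mathcal D=\{|E|\le4,\ 0<\eta\le R\}$ and $\mathcal D'=\{|E|\le4,\ 0<\eta\le2R\}$. On $\mathcal D'$ we have $\eta\le C\rho$. By (2), $\partial_\eta\rho=\operatorname{Re}m_{sc}'\ge-|m_{sc}|^2/(1+|m_{sc}|^2)$. Hence $\eta\,\partial_\eta\log n\ge|m_{sc}|^2\ge\gamma$ on $\mathcal D'$, for a constant $\gamma>0$. Thus
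$$n(z[s])\ge s^\gamma n(z)\qquad(s\ge1,\ z[s]\in\mathcal D').\tag{4}$$

### The Hanson–Wright inequality

Let $\xi$ have independent, centered, real coordinates with $\psi_2$ norms at most $2K$. For a real matrix $A$, let $Q=\xi^TA\xi-\mathbb E\xi^TA\xi$. By [19],
$$\mathbb P(|Q|>s)\le2\exp\Big(-c\min\Big\{\frac{s^2}{\|A\|_{HS}^2},\frac s{\|A\|}\Big\}\Big).\tag{5}$$
We also use the standard equivalent form: $\log\mathbb Ee^Q\le C\|A\|_{HS}^2$ when $\|A\|\le c$. Separating real and imaginary parts extends (5), with other constants, to complex matrices and to the rows of $\sqrt NH$.

### Removing a row

Let $H^{(i)}$ be the minor without row and column $i$. Let $G^{(i)}$ be its resolvent, and $m^{(i)}=N^{-1}\operatorname{Tr}G^{(i)}$. Write $\mathbb E_i$ and $\mathbb P_i$ for expectation and probability conditional on this minor. With $\mathbf h$ the $i$th column of $H$ without its diagonal entry, define
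$$w_i=z+m^{(i)},\qquad Z_i=\mathbf h^*G^{(i)}\mathbf h-m^{(i)}-H_{ii},\qquad\zeta_i=Z_i/w_i .$$
We drop the index $i$ when it is fixed. Note that $\mathbb E_i\zeta=0$, and that $w$ and $w+Z$ are analytic self-maps of the upper half-plane.

Schur's formula and its logarithmic derivative give
$$\frac{\det(z-H)}{\det(z-H^{(i)})}=w+Z=-\frac1{G_{ii}},\qquad k(m-m^{(i)})=-\eta\,\frac{w'+Z'}{w+Z}.\tag{6}$$
In particular $|m-m^{(i)}|\le1/k$. Also $1+wG_{ii}=\zeta/(1+\zeta)$ and $(m-m^{(i)})G_{ii}=G_{ii}'/N$. Add these two identities, average over $i$, and multiply by $k$. This gives the exact equation
$$bX+\frac{X^2}k=\frac kN\sum_{i=1}^N\frac{\zeta_i}{1+\zeta_i}+\eta m'.\tag{7}$$

Define
$$\widehat X_i=k(m^{(i)}-m_{sc})-\eta\frac{w'}{w},\qquad Y_i=\frac{|Z|+\eta|Z'|}{|w|}.$$
The variable $\widehat X_i$ depends only on the minor. Since
$$\frac{w'+Z'}{w+Z}-\frac{w'}w=\frac{Z'}w-\frac Zw\cdot\frac{w'+Z'}{w+Z},$$
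we always have
$$|X-\widehat X_i|\le Y_i.\tag{8}$$

Call the minor *regular* at $z\in\mathcal D$ if $|m^{(i)}-m_{sc}|\le3\rho/4$. In that case $1/4\le|w|\le C$. The matrices $G^{(i)}/N$ and $\eta(G^{(i)})^2/N$ have norm at most $1/k$, and squared Hilbert–Schmidt norm at most $\operatorname{Im}m^{(i)}/k\le2\sigma^2$. The entry $H_{ii}$ is controlled using $1/N\le C\sigma^2$. So, for a regular minor, (5) shows that $Y=Y_i$ satisfies
$$\mathbb P_i(Y>s)\le C\exp\big(-c\min\{s^2/\sigma^2,\ ks\}\big)\qquad(s\ge0).\tag{9}$$

### The largest bad scale

Let $q=1.01$. For $z\in\mathcal D$ define
$$T=T(z)=\max\big\{q^j:\ j\ge1,\ z[q^j]\in\mathcal D',\ |m-m_{sc}|\ge\rho/8\text{ at }z[q^j]\big\},$$
with $\max\emptyset=0$.

**Lemma 4.** Let $z\in\mathcal D$ and $k\ge4$. If $T=0$, then $|X|\le n/4$. Moreover, for every realization of $H$ and every $p\ge1$,
$$(\mathbb E_i|G_{ii}|^p)^{1/p}\le C_p(1+T).$$

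The left side depends only on the minor, so $T$ may be evaluated at any matrix with that minor.

*Proof.* Fix the realization and a number $s\ge\max(1,T)$. Suppose first that $s\eta\le R$. Choose $j\ge1$ with $q^{j-1}\le s<q^j$. Since $q^j>T$, (1) gives
$$|m-m_{sc}|(z[s])\le\Big(\frac18+0.01\cdot\frac{17}8\Big)\rho(z[q^j])\le\frac14\rho(z[s]).$$
The case $s=1$ is the first assertion.

It also follows that $|w(z[s])|\ge1/2$ and $\operatorname{Im}m^{(i)}(z[s])\le2$. These two facts concern the minor alone. By (5) they imply
$$\mathbb P_i(|G_{ii}(z[s])|>4)\le\mathbb P_i(|Z(z[s])|>1/4)\le Ce^{-cks}.$$
If $s\eta>R$, then $|G_{ii}(z[s])|\le1$ deterministically. In both cases (1) yields $\mathbb P_i(|G_{ii}(z)|>4s)\le Ce^{-cs}$. Integrate over $s$. ∎

## 3. Tilting one row

For a real function $D$ of the $i$th row, write $\mathbb E^D[\,\cdot\,]=\mathbb E_i[\,\cdot\,e^D]/\mathbb E_ie^D$.

**Lemma 5.** There are $c_0\in(0,1)$ and $n_0\ge4$ with the following property. Let $z\in\mathcal D$ with $n\ge n_0$, and fix a minor that is regular at $z$. Let $Y\ge|\zeta|$ be any variable satisfying (9). Suppose $|D|\le\tau Y$ with $0\le\tau\le c_0k$. Then:

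(a) $(\mathbb E^DY^p)^{1/p}\le C_p(\sigma+\tau\sigma^2)$ for $p\ge1$.

(b) If $\tau\sigma\le1$, then for every square-integrable $U$,
$$\mathbb E^DU=\mathbb E_iU+\mathbb E_i[U(D-\mathbb E_iD)]+O\big(\tau^2\sigma^2(\mathbb E_i|U|^2)^{1/2}\big).$$

(c) $|\mathbb E^D\zeta|\le C\tau\sigma^2$.

(d) $\mathbb E^D|G_{ii}|^2\le C(1+T)^2$, and for $j=2,3$,
$$\mathbb E^D\Big|\frac{\zeta^j}{1+\zeta}\Big|\le C(\sigma+\tau\sigma^2)^j(1+T).$$

The constants depend only on $K$ and on the constants in (9).

*Proof.* Norms $\|\cdot\|_p$ refer to $\mathbb P_i$. Integrating (9) gives
$$\mathbb E_ie^{\omega Y}\le e^{C\omega^2\sigma^2}\qquad(1/\sigma\le\omega\le ck).$$
Take $\omega=\max(\tau,1/\sigma)$. Since $k\sigma=\sqrt n$, we have $\omega\le c_0k$ once $n_0\ge c_0^{-2}$. By Jensen's inequality, the density $f=e^D/\mathbb E_ie^D$ satisfies $f\le e^{\omega Y}\mathbb E_ie^{\omega Y}$. For small $c_0$ it follows that
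$$\|f\|_2\le e^{C\omega^2\sigma^2},\qquad\mathbb E^De^{\omega Y}\le e^{C\omega^2\sigma^2}.\tag{10}$$

(a) By (10), the tilted probability that $Y>C\omega\sigma^2+s/\omega$ is at most $e^{-s}$. Now use $1/\omega\le\omega\sigma^2\le\sigma+\tau\sigma^2$.

(b) When $\tau\sigma\le1$, we have $\|D\|_4\le C\tau\sigma$ and $\mathbb E_ie^D\ge c$. Also
$$\|e^D-1-D\|_2\le\tau^2\|Y^2e^{Y/\sigma}\|_2\le C\tau^2\sigma^2 .$$
Hence $\|f-1-(D-\mathbb E_iD)\|_2\le C\tau^2\sigma^2$, which gives (b).

(c) Use (a) if $\tau\sigma\ge1$. Otherwise use (b) and $\mathbb E_i\zeta=0$.

(d) If $Y\le1/2$, then $|G_{ii}|\le8$. On the complement, Hölder's inequality, (9), (10) and Lemma 4 give
$$\mathbb E^D\big[|G_{ii}|^2\mathbf 1_{Y>1/2}\big]\le\|f\|_2\,\|G_{ii}\|_8^2\,\mathbb P_i(Y>1/2)^{1/4}\le Ce^{Cc_0^2k-ck}(1+T)^2 .$$
We used $\sigma^2\le1/k$. Taking $c_0$ small proves the first bound. The second follows from $(1+\zeta)^{-1}=-wG_{ii}$, Cauchy–Schwarz and (a). ∎

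## 4. Proof of Theorem 1

**Proposition 6.** Let $z\in\mathcal D$, $n\ge n_0$, and $W=\min(|X|,n/8)$. For $1\le\tau\le c_0n$,
$$\mathbb Ee^{\tau W}\le e^{C\tau^2}+Cn\,e^{\tau n/8}\,\mathbb ET.\tag{11}$$

*Proof.* Let $\chi:[0,\infty)\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,n/4]$ and to $0$ on $[n/2,\infty)$. Put
$$F=e^{\tau W},\qquad u(x)=\chi(|x|)\,\frac{\bar x}{\max(1,|x|)} .$$
Then $|u|\le1$, and $u$ is $2$-Lipschitz on $\mathbb C$.

Fix $i$ and the minor. If the minor is not regular, then $|X|>3n/4-1\ge n/2$, so $u(X)=0$. If it is regular, (8) shows that $F$ equals a function of the minor times $e^D$, with $|D|\le\tau Y_i$. Decompose
$$u(X)\frac\zeta{1+\zeta}=u(\widehat X_i)\,\zeta+\big(u(X)-u(\widehat X_i)\big)\zeta-u(X)\frac{\zeta^2}{1+\zeta}.$$
Apply parts (c), (a) and (d) of Lemma 5 to the three terms. Since $\tau\ge1$ and $\tau\sigma^2\le1$, we have $(\sigma+\tau\sigma^2)^2\le4\tau\sigma^2$. Therefore
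$$\Big|\mathbb E^D\Big[u(X)\frac\zeta{1+\zeta}\Big]\Big|\le C\tau\sigma^2(1+T).$$
The left side depends only on the minor. Multiplying by $F$ and taking expectations gives
$$\Big|\mathbb E\Big[Fu(X)\frac{\zeta_i}{1+\zeta_i}\Big]\Big|\le C\tau\sigma^2\,\mathbb E[(1+T)F].$$

Where $u(X)\ne0$, we have $|X/k|\le\rho/2$ and $\eta|m'|\le\operatorname{Im}m\le2\rho$. Also $Xu(X)\ge0$ and $|b|\ge2\rho$. Testing (7) against $Fu(X)$ thus yields
$$\rho\,\mathbb E[FXu(X)]\le\big|\mathbb E[FXu(X)(b+X/k)]\big|\le C\tau\rho\,\mathbb E[(1+T)F].$$

If $T=0$, then $Xu(X)\ge W-1$ by Lemma 4. Otherwise $W\le nT$. Since $F\le e^{\tau n/8}$ and $\tau\le n$, we obtain
$$\mathbb E[(W-C_1\tau)F]\le Cn\,e^{\tau n/8}\,\mathbb ET$$
for a constant $C_1$. The pointwise inequality
$$F\le(W-C_1\tau)F+(C_1\tau+1)e^{\tau(C_1\tau+1)}$$
now gives (11). ∎

**Step 1: descent in $\eta$.** Apply Markov's inequality to (11), with $\tau$ a small multiple of $n$. For some $c_1\in(0,1]$, and all $z\in\mathcal D$ with $n$ larger than a constant, this gives
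$$\mathfrak p(z)\le e^{-2c_1n^2}+Cn\,\mathbb ET.\tag{12}$$

We claim that $\mathfrak p(z)\le e^{-c_1n^2}$ for all $z\in\mathcal D'$ with $n\ge n_1$, where $n_1$ is a large constant. By (3), this holds for $\eta\ge R$. Let $z\in\mathcal D$ with $n\ge n_1$, and suppose the claim holds at all heights at least $q\eta$. By (4),
$$\mathbb ET^p\le\sum_{j\ge1}q^{pj}\exp(-c_1q^{2\gamma j}n^2)\le C_p\exp(-c_1q^{2\gamma}n^2),\tag{13}$$
where $C_p$ does not depend on $n_1$. Since $q^{2\gamma}>1$, (12) gives the claim at $z$ if $n_1$ is large enough.

Induction over the ranges $\eta\ge q^{-l}R$, $l=0,1,\dots$, proves the claim. Hence (13) holds whenever $z\in\mathcal D$ and $n\ge n_1$.

**Step 2: the rectangle $\mathcal D$.** Let $z\in\mathcal D$ and $t\ge t_0$, where $t_0\ge n_1$ is a large constant. If $n\ge8t$, use (11) and (13) with $\tau=c_2t$, where $c_2$ is small. The last term in (11) is then bounded, and
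$$\mathbb P(|X|\ge t)\le e^{-\tau t}(e^{C\tau^2}+C)\le Ce^{-ct^2}.$$

Suppose instead that $n<8t$. If $t>N/16$, then $|X|\le2N<32t$. Otherwise $8t\le N/2\le n(E+\mathrm iR)$, so there is $z'=z[s]\in\mathcal D$ with $s\ge1$ and $n(z')=8t$. By (1),
$$|X(z)|\le|X(z')|+Ns\eta\,\big(\operatorname{Im}m(z')+\rho(z')\big)\le2|X(z')|+16t .$$
In all cases $\mathbb P(|X(z)|\ge32t)\le Ce^{-ct^2}$. So $\|X(z)\|_{\psi_2}\le C$ on $\mathcal D$.

**Step 3: the remaining $z$.** Let $\varphi\in C^2(\mathbb R)$ be supported in a bounded interval $J$. Fix a smooth even cutoff $\chi_0$, supported in $[-1,1]$ and equal to $1$ near $0$. Set
$$\tilde\varphi(x+\mathrm iy)=(\varphi(x)+\mathrm iy\varphi'(x))\,\chi_0(y/|J|).$$
Then $|\bar\partial\tilde\varphi|\le C\|\varphi''\|_\infty|y|$. The Helffer–Sjöstrand formula $\varphi(\lambda)=\pi^{-1}\int_{\mathbb C}\bar\partial\tilde\varphi(z)(\lambda-z)^{-1}d^2z$ gives
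$$|\nu(\varphi)|\le C\|\varphi''\|_\infty\int_J\int_0^{|J|}|X(x+\mathrm iy)|\,dy\,dx.\tag{14}$$
For $J=[-3,3]$, the region of integration lies in $\mathcal D$.

Fix a smooth $g$ with $\mathbf 1_{[-2,2]}\le g\le\mathbf 1_{[-3,3]}$. For any bounded $C^2$ function $\varphi$,
$$|\nu(\varphi(1-g))|\le\|\varphi\|_\infty\sum_j(1-g(\lambda_j))=\|\varphi\|_\infty|\nu(g)| .$$
Applying (14) to $g$ and to $\varphi g$, we get
$$\|\nu(\varphi)\|_{\psi_2}\le C\big(\|\varphi\|_\infty+\|\varphi\|_{C^2[-3,3]}\big).\tag{15}$$
For $z\notin\mathcal D$, take $\varphi(x)=\eta/(x-z)$. Then $\nu(\varphi)=X(z)$, and the right side of (15) is bounded. This proves Theorem 1. ∎

## 5. Proof of Corollary 2, and optimality

**(a)** Cover the region by $O(1/\eta)$ discs, each with center at some height $y\ge\eta$ and radius $y/4$. On such a disc, $\sup|m-m_{sc}|$ is at most a constant times the average of $|m-m_{sc}|$ over the doubled disc. Its $\psi_2$ norm is therefore at most $C/(N\eta)$. Take a union bound.

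**(b)** The semicircle density $\varrho$ is concave on $[-2,2]$. If $x_0$ is the midpoint of $I$, concavity gives $\varrho(x)\le3\varrho(x_0)\le6\mu(I)/|I|$ for $|x-x_0|\le|I|$.

Choose $C^2$ functions $0\le\varphi_-\le\mathbf 1_I\le\varphi_+\le1$ that differ only within distance $\varepsilon|I|/24$ of the endpoints of $I$, with $\|\varphi_\pm''\|_\infty\le C(\varepsilon|I|)^{-2}$. Then
$$|\nu(I)|\le\varepsilon N\mu(I)+\max_\pm|\nu(\varphi_\pm)| .$$
By (14) and Theorem 1, $\|\nu(\varphi_\pm)\|_{\psi_2}\le C\varepsilon^{-2}$.

**(c)** Take $\varepsilon=1/2$ and $t=N\mu(I)/2$ in (b). For the second bound take $I=(2-x,2]$, for which $\mu(I)\ge cx^{3/2}$.

**(d)** Define the smoothed counting function
$$L(z)=\int\Big(1-\frac1\pi\arg(z-x)\Big)\nu(dx),\qquad \arg\in(0,\pi).$$
It satisfies
$$\pi\eta\,\partial_\eta L=\operatorname{Re}X,\qquad\pi\eta\,\partial_EL=\operatorname{Im}X.\tag{16}$$
With $v=(x-E)/\eta$, the difference between $\mathbf 1_{x\le E}$ and the integrand is
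$$-\frac{v}{\pi(1+v^2)}+O\Big(\frac1{1+v^2}\Big).$$
This gives a form of Pleijel's inequality: $|\nu((-\infty,E])-L(z)|\le C(|X(z)|+N\eta)$. The same holds for the open half-line.

Let $I$ be any bounded interval, with $d=|I|$, or any left half-line, with $d=1$. Denote its finite endpoints by $E_a$. Put $e_a=1$ at a right endpoint and $e_a=-1$ at a left endpoint, and set
$$z_a=E_a+\mathrm i\eta,\qquad S(\eta)=\sum_ae_aL(z_a).$$
We have
$$\begin{gathered}|\nu(I)-S(\eta)|\le CN\eta+C\sum_a|X(z_a)|,\\ \|S(\eta)-S(\eta')\|_{\psi_2}\le C|\log(\eta/\eta')|,\\ \|S(\eta)\|_{\psi_2}\le C\log(2+d/\eta).\end{gathered}\tag{17}$$
The second bound comes from integrating (16) vertically. It reduces the third to the case $\eta\ge d$. That case follows from horizontal integration for a bounded interval, and from (15) for a half-line.

Taking $N\eta$ to be a small multiple of $t$ gives
$$\mathbb P(|\nu(I)|\ge t)\le2\exp\big(-ct^2/\log^2(2+Nd/t)\big).\tag{18}$$
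Part (d) follows by taking differences of half-lines and using $\nu(\mathbb R)=0$. ∎

**The exponent is optimal.** Suppose Theorem 1 held with $t^\alpha$ in place of $t^2$, for some $\alpha>2$. The proof of (18) would then give the bound $2\exp(-c(t/\log N)^\alpha)$ for $I=(-\infty,0]$ and $t=\sqrt N$. This contradicts Theorem 3(ii).

**Sub-Gaussianity is necessary.** Let the off-diagonal entries have a fixed law of variance one, and let the diagonal entries have bounded second moments. Suppose the conclusion of Theorem 1 holds at $z=\mathrm i$.

For even $N$, write $H=A+B$, where $A$ consists of the entries $H_{2j-1,2j}$ and their conjugates. If all these entries have modulus at least $M$, the resolvent identity gives
$$|m(\mathrm i)|\le(1+N^{-1/2}\|B\|_{HS})/M .$$
Independently of $A$, we have $\|B\|_{HS}\le C\sqrt N$ with probability at least $1/2$. Since $|m_{sc}(\mathrm i)|>0.6$, for a large constant $M$ these two events force $|X(\mathrm i)|\ge N/2$. Hence
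$$\tfrac12\,\mathbb P(|x_{12}|\ge M\sqrt N)^{N/2}\le2e^{-cN^2/4}$$
for all even $N$. So $x_{12}$ is sub-Gaussian.

## 6. A lemma on quadratic forms

The exact constant in Theorem 3 requires an asymptotically sharp form of (5).

**Lemma 7.** Let $\xi$ have independent, centered, real coordinates of variance one and $\psi_2$ norm at most $2K$. Let $A$ be real symmetric with zero diagonal. Put $Q=\xi^TA\xi$, $\delta=\|A\|$, and $v=\|A\|_{HS}^2=\frac12\mathbb EQ^2$. If $0<\delta\le c$, then
$$\log\mathbb Ee^Q=(1+O(\delta^{1/4}))\,v .$$

*Proof.* For $0\le s\le1$, let $\langle\cdot\rangle_s$ denote expectation under the law tilted by $e^{sQ}$. Use Jensen's inequality, Cauchy–Schwarz, $\mathbb Ee^{sQ}\ge1$ and the Hanson–Wright inequality. For real $U$ they give
$$\langle U\rangle_s\le2\log\langle e^{U/2}\rangle_s\le\log\mathbb Ee^U+\log\mathbb Ee^{2sQ}\le\log\mathbb Ee^U+Cv.\tag{19}$$

Let $y=A\xi$, so that $Q=\sum_j\xi_jy_j$. The variable $y_j$ does not depend on $\xi_j$, and neither does $Q-2\xi_jy_j$.

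Put $\Lambda_j(x)=\log\mathbb Ee^{x\xi_j}$. Then $\Lambda_j'(x)=x+O(\min(x^2,|x|))$. For $|x|\le1$ this is Taylor's formula. For $|x|>1$ it follows from convexity and $0\le\Lambda_j(x)\le Cx^2$. Conditioning on all coordinates but one, we get
$$\begin{aligned}\langle Q\rangle_s&=\sum_j\langle y_j\Lambda_j'(2sy_j)\rangle_s\\&=(2s+O(\delta^{1/4}))\langle|y|^2\rangle_s+O(\langle\Sigma\rangle_s),\end{aligned}\tag{20}$$
where $\Sigma=\sum_jy_j^2\mathbf 1_{|y_j|>\delta^{1/4}}$.

The matrix $A^2/\delta$ has norm $\delta$ and squared Hilbert–Schmidt norm at most $v$. So (19) with $U=\pm(|y|^2-v)/\delta$ gives $\langle|y|^2\rangle_s=(1+O(\delta))v$.

To bound $\Sigma$, let $\mathbf g$ be a standard Gaussian vector. Let $B$ be diagonal with independent Bernoulli$(\delta)$ entries, and take $\xi,\mathbf g,B$ independent. For small $\delta$,
$$e^{\Sigma/(4\delta)}\le\prod_j\big(1-\delta+\delta e^{y_j^2/(2\delta)}\big)=\mathbb E_{B,\mathbf g}\exp(\delta^{-1/2}\mathbf g^TBA\xi).$$
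Integrate successively in $\xi$, $\mathbf g$ and $B$. Using $\|A^2/\delta\|=\delta$ in the last two steps, we obtain
$$\mathbb Ee^{\Sigma/(4\delta)}\le\mathbb E\exp\big(C\delta^{-1}|AB\mathbf g|^2\big)\le\mathbb E\exp\Big(C'\delta^{-1}\sum_jB_{jj}(A^2)_{jj}\Big)\le e^{C''v}.$$
By (19), $\langle\Sigma\rangle_s\le C\delta v$.

Now (20) reads $\langle Q\rangle_s=2sv+O(\delta^{1/4}v)$. Integrate over $s\in[0,1]$. ∎

## 7. Proof of Theorem 3

Take a sequence as in part (ii); note that $t\to\infty$. Fix a real $\theta\ne0$, and put
$$\tau=\theta t/\ell,\qquad\eta_1=\ell^2t/N,\qquad\eta_2=d/\ell^2 .$$
Then $\log(\eta_2/\eta_1)=(1+o(1))\ell$. Constants may now depend on $\kappa$ and $\theta$.

For $\eta\in[\eta_1,\eta_2]$ we have
$$k\ge\ell^2t,\qquad\eta\le d/\ell^2\le4/\ell^2,\qquad|\tau|\sqrt\ell\to\infty,\qquad|\tau|/k\to0.\tag{21}$$
At the points $z_a$ we also have $\rho\asymp1$, $\sigma^2\asymp1/k$ and $|m_{sc}'|\le C$.

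Let $\widetilde{\mathbb P}$ and $\widetilde{\mathbb E}$ refer to the law of $H$ tilted by $e^{\tau S(\eta)}$.

**Proposition 8.** Uniformly in $\eta\in[\eta_1,\eta_2]$,
$$\widetilde{\mathbb E}X(z_a)=-\frac{e_a\tau}{2\pi\beta}+o(|\tau|).$$

*Proof.* We take the tilted expectation of (7) at $z_a$. All estimates below are uniform in $\eta$, in $i$, and in the minors considered.

**Step 1: crude bounds.** By (17), $\|\tau S(\eta)\|_{\psi_2}\le Ct$. Therefore
$$\|d\widetilde{\mathbb P}/d\mathbb P\|_{L^2(\mathbb P)}\le e^{Ct^2}.\tag{22}$$
So $\widetilde{\mathbb P}(\mathcal A)\le e^{Ct^2}\mathbb P(\mathcal A)^{1/2}$ for every event $\mathcal A$. It follows that $\widetilde{\mathbb E}|U|^2\le Ct^2$ whenever $\|U\|_{\psi_2}\le C$.

By Theorem 1 and Cauchy's formula, $k(m-m_{sc})$ and $k\eta(m-m_{sc})'$ have bounded $\psi_2$ norms. Hence
$$\widetilde{\mathbb E}\big[|X|^2/k+\eta|m'|\big]\le Ct/\ell^2=o(|\tau|).\tag{23}$$
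Since $|m-m^{(i)}|\le1/k$, the same $\psi_2$ bounds hold with $m^{(i)}$ in place of $m$.

Let $\Omega_i$ be the event, determined by the minor, that for every $a$,
$$|m^{(i)}(z_a)-m_{sc}(z_a)|\le1/\ell,\qquad\eta|(m^{(i)})'(z_a)|\le1/\ell,\qquad\mathbb P_i(T(z_a)=0)>0 .$$
The preceding bounds and (13) give $\mathbb P(\Omega_i^c)\le Ce^{-ck^2/\ell^2}$.

Under $\mathbb P$, the variables $w$ and $G_{ii}$ have bounded moments of every order, by Theorem 1, Lemma 4 and (13). Recall that $\zeta/(1+\zeta)=1+wG_{ii}$. Hölder's inequality, (21) and (22) give
$$\widetilde{\mathbb E}\Big[\mathbf 1_{\Omega_i^c}\Big(1+|G_{ii}|^2+k\Big|\frac{\zeta_i}{1+\zeta_i}\Big|\Big)\Big]\le Ck\,e^{Ct^2-ck^2/\ell^2}\le e^{-k}=o(|\tau|).\tag{24}$$

**Step 2: the conditional tilt.** Fix $i$, and from now on write $\zeta_a=\zeta_i(z_a)$. Taking arguments in (6) shows that $L(z_a)+\pi^{-1}\arg(1+\zeta_a)$ depends only on the minor. Here
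$$\arg(1+\zeta)=\arg(w+Z)-\arg w\in(-\pi,\pi).$$
No multiple of $2\pi$ appears, by continuity in $z$ and the limit $\eta\to\infty$.

Thus, given the minor, $\widetilde{\mathbb E}$ is $\mathbb E^D$ with
$$D=-\frac\tau\pi\sum_ae_a\arg(1+\zeta_a).$$
Put $Y=\sum_a|\zeta_a|$ and $V=-\pi^{-1}\sum_ae_a\operatorname{Im}\zeta_a$. Then
$$|D|\le C|\tau|Y,\qquad|D-\tau V|\le C|\tau|Y^2.\tag{25}$$

On $\Omega_i$, Lemma 5 applies at each $z_a$, with parameter $C|\tau|$ and with $T=0$. Together with (24), it gives $\widetilde{\mathbb E}|G_{ii}(z_a)|^2\le C$ for every $i$. It also gives
$$k\Big|\mathbb E^D\frac{\zeta_a}{1+\zeta_a}\Big|\le C(1+|\tau|)\qquad\text{on }\Omega_i.\tag{26}$$

**Step 3: covariances.** Set
$$\Delta_i=\frac\eta N\sum_a\sum_{j\ne i}|G^{(i)}_{jj}(z_a)|^2 .$$
We use the standard identities
$$G_{jj}-G_{jj}^{(i)}=\frac{G_{ji}G_{ij}}{G_{ii}},\qquad\sum_j|G_{ij}|^2=\sum_j|G_{ji}|^2=\frac{\operatorname{Im}G_{ii}}\eta .$$
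They give $\sum_{j\ne i}|G_{jj}-G^{(i)}_{jj}|\le1/\eta$. Hence $\widetilde{\mathbb E}\Delta_i\le C(\eta+1/k)\le C/\ell^2$.

Let $\Omega_i'=\Omega_i\cap\{\Delta_i\le1/\ell\}$. Then $\widetilde{\mathbb P}(\Omega_i')\ge1-C/\ell$. By (26), the minors in $\Omega_i\setminus\Omega_i'$ contribute $O((1+|\tau|)/\ell)=o(|\tau|)$ to $k\widetilde{\mathbb E}[\zeta_a/(1+\zeta_a)]$.

Fix a minor in $\Omega_i'$. Extend $Z$ and $m^{(i)}$ to the lower half-plane by conjugation. For $z,z'$ among the $z_a$ and their conjugates, expanding the quadratic forms gives
$$\begin{aligned}\mathbb E_i[Z(z)Z(z')]&=\frac2{\beta N^2}\operatorname{Tr}G^{(i)}(z)G^{(i)}(z')+O\Big(\frac{\Delta_i}k+\frac1N\Big)\\&=\frac2{\beta N}\,\frac{m^{(i)}(z)-m^{(i)}(z')}{z-z'}+O\Big(\frac1{k\ell}\Big).\end{aligned}$$
The quotient is a derivative if $z=z'$. It is $O(1/d)$ if the two points belong to different endpoints. By (2), $|w(z_a)|=1+O(1/\ell)$. Therefore
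$$k\,\mathbb E_i[\zeta_a\zeta_{a'}]=O(1/\ell),\qquad k\,\mathbb E_i[\zeta_a\bar\zeta_{a'}]=\frac2\beta\rho(z_a)\mathbf 1_{a=a'}+O(1/\ell),\tag{27}$$
and so
$$k\,\mathbb E_i[\zeta_aV]=-\frac{\mathrm i\,e_a\rho(z_a)}{\pi\beta}+O(1/\ell).\tag{28}$$

**Step 4: linear response.** We show that, on $\Omega_i'$,
$$\mathbb E^D\frac{\zeta_a}{1+\zeta_a}=\tau\,\mathbb E_i[\zeta_aV]+o(|\tau|/k).\tag{29}$$

*Case $|\tau|\le k^{1/4}$.* Write $\zeta/(1+\zeta)=\zeta-\zeta^2+\zeta^3/(1+\zeta)$. Lemma 5(b),(d), together with (25) and (27), gives
$$\mathbb E^D\zeta_a=\tau\mathbb E_i[\zeta_aV]+O\big((|\tau|+\tau^2)k^{-3/2}\big),$$
$$\mathbb E^D\zeta_a^2=O\big((k\ell)^{-1}+|\tau|k^{-3/2}\big),\qquad\mathbb E^D\Big|\frac{\zeta_a^3}{1+\zeta_a}\Big|=O(k^{-3/2}).$$
All the errors are $o(|\tau|/k)$, because $k^{-1/2}\le1/\ell=o(|\tau|)$.

*Case $|\tau|>k^{1/4}$.* Lemma 5(d) gives
$$\mathbb E^D\Big|\frac{\zeta_a^2}{1+\zeta_a}\Big|\le C\Big(\frac1k+\frac{\tau^2}{k^2}\Big)=o(|\tau|/k).$$
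It remains to compute $\mathbb E^DU$ for $U=\operatorname{Re}\zeta_a$ and $U=\operatorname{Im}\zeta_a$. For $|s|\le1$, put
$$\Psi(s)=\log\mathbb E_ie^{D+s\tau U},\qquad Q_s=\tau(V+sU).$$
For any two exponents $D_1,D_2$, Jensen's inequality gives
$$\mathbb E^{D_2}(D_1-D_2)\le\log\mathbb E_ie^{D_1}-\log\mathbb E_ie^{D_2}\le\mathbb E^{D_1}(D_1-D_2).$$
Apply this to $D+s\tau U$ and $Q_s$. By (25) and Lemma 5(a),
$$|\Psi(s)-\log\mathbb E_ie^{Q_s}|\le C|\tau|\Big(\frac1k+\frac{\tau^2}{k^2}\Big)=o(\tau^2/k).$$

Split $Q_s=Q'+Q''$, where $Q'$ contains the off-diagonal entries of the matrices $G^{(i)}(z_a)$. In the standardized real coordinates of the row, $Q'$ is a form as in Lemma 7, with $\delta\le C|\tau|/k\to0$ and $v\le C\tau^2/k$. The remainder is
$$Q''=\alpha_ix_{ii}+\sum_{j\ne i}\alpha_j(|x_{ji}|^2-1),$$
where
$$\max_{j\ne i}|\alpha_j|\le\frac{C|\tau|}k,\qquad\sum_j\alpha_j^2\le C\tau^2\Big(\frac{\Delta_i}k+\frac1N\Big)\le\frac{C\tau^2}{k\ell}.$$
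In particular $\mathbb E_i(Q'')^2=o(\tau^2/k)$. For every fixed real $p$, Lemma 7 and the Hanson–Wright inequality give
$$\log\mathbb E_ie^{pQ'}=\frac{p^2}2\mathbb E_iQ_s^2+o(\tau^2/k),\qquad\log\mathbb E_ie^{pQ''}=o(\tau^2/k).$$
Apply Hölder's inequality, with exponent $p>1$ on the first factor, to $e^{Q_s}=e^{Q'}e^{Q''}$ and to $e^{Q'/p}=e^{Q_s/p}e^{-Q''/p}$. Then let $p\downarrow1$. We obtain
$$\Psi(s)=\frac{\tau^2}2\,\mathbb E_i(V+sU)^2+o(\tau^2/k).$$

The function $\Psi$ is convex, so $\Psi'(0)=\tau\mathbb E^DU$ lies between its difference quotients at $\pm s$. For fixed $s>0$, both quotients equal
$$\tau^2\mathbb E_i[UV]+O(s\tau^2/k)+o(\tau^2/k).$$
Letting $s\downarrow0$ proves (29).

**Step 5: conclusion.** Insert (23), (24), (28) and (29) into (7), and use the bound of Step 3 on $\Omega_i\setminus\Omega_i'$. This gives
$$b\,\widetilde{\mathbb E}X(z_a)=-\frac{\mathrm i\,e_a\rho\,\tau}{\pi\beta}+o(|\tau|).$$
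By (2), $b=m_{sc}-1/m_{sc}=2\mathrm i\rho+O(\eta)$. Dividing by $b$ proves the proposition. ∎

**Proof of Theorem 3(ii).** Let $\Phi(\eta)=\log\mathbb Ee^{\tau S(\eta)}$. By (16) and Proposition 8, uniformly on $[\eta_1,\eta_2]$,
$$\eta\,\Phi'(\eta)=\frac\tau\pi\sum_ae_a\operatorname{Re}\widetilde{\mathbb E}X(z_a)=-(1+o(1))\frac{r\tau^2}{2\pi^2\beta}.$$
By (17) and (21),
$$|\Phi(\eta_2)|\le C(|\tau|\log\ell+\tau^2\log^2\ell)=o(\tau^2\ell).$$
Integrating from $\eta_1$ to $\eta_2$, we find that for every real $\theta$,
$$\frac\ell{t^2}\log\mathbb E\exp\Big(\theta\,\frac{t^2}\ell\cdot\frac{S(\eta_1)}t\Big)\longrightarrow\frac{r\theta^2}{2\pi^2\beta}.$$

We use the following case of the Gärtner–Ellis theorem [22, Theorem 2.3.6]. Suppose $v_N\to\infty$ and $v_N^{-1}\log\mathbb Ee^{\theta v_NU_N}\to A\theta^2/2$ for all real $\theta$, where $A>0$. Then $v_N^{-1}\log\mathbb P(\pm U_N\ge x)\to-x^2/(2A)$ for every $x>0$. Hence
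$$\frac\ell{t^2}\log\mathbb P(\pm S(\eta_1)\ge xt)\longrightarrow-\frac{\beta\pi^2x^2}{2r}\qquad(x>0).\tag{30}$$

Use the first bound of (17) at height $t/(N\ell)$, and the second between that height and $\eta_1$. This gives
$$|\nu(I)-S(\eta_1)|\le Ct/\ell+U,\qquad\|U\|_{\psi_2}\le C\log\ell .$$
For fixed $\varepsilon>0$, it follows that eventually
$$\mathbb P(|\nu(I)-S(\eta_1)|>\varepsilon t)\le2\exp(-c\varepsilon^2t^2/\log^2\ell).$$
This is negligible at speed $t^2/\ell$. Apply (30) with $x=1\pm\varepsilon$ and let $\varepsilon\downarrow0$. Since $\ell\sim\log(Nd/t)$, part (ii) follows. ∎

**Proof of Theorem 3(i).** Part (ii) holds along every admissible sequence, and $\beta\pi^2/(2r)>1$. So there is $C_0=C_0(K,\kappa)$ such that $\mathbb P(|\nu(I)|\ge t)\le2e^{-t^2/\ell}$ whenever $\ell\ge C_0$ and $t^2/\ell\ge C_0$. If $\ell\le C_0$, use (18). If $t^2/\ell\le C_0$, the assertion is trivial for $c\le(\log2)/C_0$. ∎

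## References

1. L. Erdős, B. Schlein, H.-T. Yau, *Semicircle law on short scales and delocalization of eigenvectors for Wigner random matrices*, Ann. Probab. 37 (2009); arXiv:0711.1730.
2. L. Erdős, B. Schlein, H.-T. Yau, *Wegner estimate and level repulsion for Wigner random matrices*, arXiv:0811.2591.
3. L. Erdős, H.-T. Yau, J. Yin, *Rigidity of eigenvalues of generalized Wigner matrices*, Adv. Math. 229 (2012).
4. T. Tao, V. Vu, *Random matrices: Sharp concentration of eigenvalues*, arXiv:1201.4789.
5. C. Cacciapuoti, A. Maltsev, B. Schlein, *Bounds for the Stieltjes transform and the density of states of Wigner matrices*, Probab. Theory Related Fields 163 (2015).
6. F. Götze, A. Naumov, A. Tikhomirov, *Local semicircle law under moment conditions. Part I: The Stieltjes transform*, arXiv:1510.07350.
7. F. Götze, A. Naumov, A. Tikhomirov, D. Timushev, *On the local semicircular law for Wigner ensembles*, arXiv:1602.03073.
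8. A. Guionnet, O. Zeitouni, *Concentration of the spectral measure for large matrices*, Electron. Commun. Probab. 5 (2000).
9. P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).
10. P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, arXiv:2312.13335.
11. H. Döring, P. Eichelsbacher, *Moderate deviations for the eigenvalue counting function of Wigner matrices*, arXiv:1104.0221.
12. H. H. Nguyen, *Random matrices: overcrowding estimates for the spectrum*, arXiv:1709.06682.
13. M. Ledoux, B. Rider, *Small deviations for beta ensembles*, Electron. J. Probab. 15 (2010).
14. L. Erdős, Y. Xu, *Small deviation estimates for the largest eigenvalue of Wigner matrices*, Bernoulli 29 (2023); arXiv:2112.12093.
15. Z. Bao, G. Cipolloni, L. Erdős, J. Henheik, O. Kolupaiev, *Law of fractional logarithm for random matrices*, arXiv:2503.18922.
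16. S. N. Majumdar, C. Nadal, A. Scardicchio, P. Vivo, *Index distribution of Gaussian random matrices*, Phys. Rev. Lett. 103 (2009).
17. L. Benigni, P. Lopatto, *Optimal delocalization for generalized Wigner matrices*, arXiv:2007.09585.
18. M. Osman, *Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices*, arXiv:2609.11630.
19. M. Rudelson, R. Vershynin, *Hanson–Wright inequality and sub-Gaussian concentration*, Electron. Commun. Probab. 18 (2013).
20. K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).
21. S. Chatterjee, *Stein's method for concentration inequalities*, Probab. Theory Related Fields 138 (2007).
22. A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
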